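# Minimum-Cost Flow in Nearly Linear Time, and Low-Treewidth Linear Programs in Linear-System Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a randomized algorithm that computes an exact minimum-cost flow in any directed graph with $m$ arcs and integer data bounded by $U$ in expected time $m\log^{O(1)}(mU)$. The best previous algorithms had a superpolylogarithmic factor $m^{o(1)}$. The same method solves linear programs with $n$ variables and treewidth $\tau$ in $\widetilde O(n\tau^{\omega-1}\log(1/\varepsilon))$ operations. This improves the previous $n\tau^{(\omega+1)/2}$ and matches the cost of one linear system.

Both results come from a random process that reduces the duality gap by a constant factor using $\widetilde O(n)$ single-coordinate updates and one fixed preconditioner.

## 1. Introduction

Dong, Lee and Ye [1] showed that linear programs of treewidth $\tau$ can be solved in time $\widetilde O(n\tau^2)$, up to accuracy factors. Their work belongs to a program with a larger aim: to solve a structured linear program as fast as a linear system with the same structure. We achieve this, up to logarithmic factors, for flows in arbitrary graphs and for programs of any given treewidth.

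**Theorem 1.** Let $G$ be a directed graph with $m$ arcs and no isolated vertices. Suppose its capacities, costs and demands are integers of absolute value at most $U\ge2$. A Las Vegas algorithm finds an exact minimum-cost flow, or reports infeasibility, in expected time $m\log^{O(1)}(mU)$.

The same bound follows for directed maximum flow, minimum $s$–$t$ cut, weighted bipartite matching and the transportation problem.

The best previous bound was $m^{1+o(1)}\log^{O(1)}U$, due to Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva [6] and made deterministic in [7]. The factor $m^{o(1)}$ there exceeds every power of $\log m$. Nearly linear time was known for dense graphs [8], planar graphs [9], graphs of polylogarithmic treewidth [1], and approximate undirected maximum flow [13]. For minimum-cost flow in general graphs it was open even for approximate solutions; see [10].

Let $\omega\ge2$ be any constant such that $k\times k$ matrices can be multiplied in $O(k^\omega)$ operations. The *dual graph* of a matrix has one vertex per row, and two rows are adjacent if some column is nonzero in both. The notation $\widetilde O$ hides powers of $\log n$.

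**Theorem 2.** Consider $\min\{c^\top x:Ax=b,\ \ell\le x\le u\}$, where $A\in\mathbb R^{d\times n}$ has full row rank. Suppose we are given:

- a tree decomposition of the dual graph of $A$ with $O(n)$ bags and width at most $\tau$, where $\tau\ge1$;
- a number $r>0$ such that some $x$ satisfies $Ax=b$ and $\ell+r\le x\le u-r$.

Let $L=\|c\|_2$, $R=\|u-\ell\|_2$ and $0<\varepsilon\le1/2$. A Las Vegas algorithm finds a feasible $x$ with $c^\top x\le \mathrm{OPT}+\varepsilon LR$ in an expected
$$\widetilde O\big(n\,\tau^{\omega-1}\log(R/(r\varepsilon))\big)$$
operations.

This is the guarantee of [1] with $\tau^2$ replaced by $\tau^{\omega-1}$. The best previous dependence was $\tau^{(\omega+1)/2}$, due to Gu and Song [2]; see also [3]. Every $\omega>9/4$ is now admissible [5], so the exponent of $\tau$ drops from $13/8$ to $5/4$, up to an arbitrarily small constant. The dense case $\tau=\Theta(n)$ was recently settled by Song [4].

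Theorem 1 holds in the word RAM model. Theorem 2 counts exact real operations, including square roots, exponentials, logarithms and random draws.

### The method

We write a primal-dual pair as $x_i=e^{\theta_i}$, $s_i=e^{-\theta_i}$ and allow it to violate the linear constraints. Coordinate $i$ is updated at a rate of at least $x_i+s_i$, by a step inversely proportional to that rate. Three facts then combine.

1. The second-order errors of the updates are paid for by a dissipation term.
2. Consequently $\sum_i(x_i+s_i)$ stays $\widetilde O(n)$, and so does the average total update rate.
3. After polylogarithmic time, the *time average* of the trajectory is nearly feasible in $\ell_\infty$ and has a smaller duality gap.

No factorization or graph decomposition is updated during the process.

**Credit.** The idea of keeping one projection fixed and restoring centrality by random coordinate updates, with exact $\ell_2$ sampling, is from Song [4], whose bound has an additive $n^2\log n$ term. Logarithmic coordinates appear in [15], iterate-dependent sampling in [16], and second-order corrections to multiplicative updates in [17]. Preconditioning flows by cuts is due to Sherman [11]. The sparse orthonormal basis and sampling tree in Section 5 are static versions of those in [1]. The new ingredients are the two processes below and their analysis with nearly linearly many updates. The one substantial external result we use is Fact 7.

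## 2. Phases

Consider a standard-form program $\min\{c^\top x:Ax=b,\ x\ge0\}$ with $n\ge2$ variables. A *feasible pair* consists of $x>0$ with $Ax=b$ and $s=c-A^\top\pi>0$ for some $\pi$. Weak duality gives $c^\top x\le\mathrm{OPT}+x^\top s$. Call a feasible pair **$\mu$-centred** if
$$x_is_i\ge\mu/2\ \text{ for all } i,\qquad x^\top s\le100n\mu .$$
A *phase* turns a $\mu$-centred pair $(x^0,s^0)$ into a $0.9\mu$-centred pair. We check the output of each phase and repeat it on failure, so a constant success probability suffices.

Operations on vectors are coordinatewise, and $\|\cdot\|$ is the Euclidean norm. Put
$$h=\sqrt{\mu x^0/s^0},\qquad v=\sqrt{x^0s^0/\mu},\qquad H=\operatorname{diag}(h),\qquad V=\ker(AH).$$
The change of variables $(x,s)\mapsto(x/h,\ hs/\mu)$ sends $(x^0,s^0)$ to $(v,v)$ and divides each product $x_is_i$ by $\mu$. The linear constraints become $x\in v+V$ and $s\in v+V^\perp$. During a phase we work in these variables. We have
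$$v_i\ge1/\sqrt2,\qquad \|v\|^2\le100n,\qquad \|v\|_1\le10n .$$

Call $(\hat x,\hat s)\in(v+V)\times(v+V^\perp)$ a **step** if there are positive vectors $\bar x,\bar s$ such that, for all $i$,
$$\bar x_i\bar s_i\ge1,\qquad |\hat x_i-\bar x_i|\le\tfrac15,\qquad \hat s_i\ge\bar s_i-\tfrac15,\qquad v^\top(\bar x+\hat s)-\|v\|^2\le63n. \tag{1}$$

**Lemma 3.** If $(\hat x,\hat s)$ is a step, then $x^+=\frac34\hat x+\frac14v$ and $s^+=\frac34\hat s+\frac14v$ form a feasible pair with $x_i^+s_i^+\ge9/16$ and $(x^+)^\top s^+\le74n$. In the original variables this pair is $0.9\mu$-centred, with constant relative slack in both conditions.

*Proof.* Since $v_i/4\ge\frac34\cdot\frac15$, we have $x^+\ge\frac34\bar x$ and $s^+\ge\frac34\bar s$. This gives positivity and the bound on the products. Since $x^+-v\perp s^+-v$,
$$(x^+)^\top s^+=v^\top(x^++s^+)-\|v\|^2=\tfrac34\big(v^\top(\hat x+\hat s)-\|v\|^2\big)+\tfrac14\|v\|^2 .$$
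The bracket is at most $63n+\|v\|_1/5\le65n$, so the total is at most $74n$. ∎

We produce steps by running a process for time $T$. It evolves deterministically between jumps. Coordinate $i$ jumps at rate $\lambda_i$, and both this rate and the jump size are determined by the current time and the past.

For a function $F$ of the state, let $\mathcal LF$ be its derivative between jumps plus $\sum_i\lambda_i\cdot(\text{change in }F\text{ if }i\text{ jumps})$. Dynkin's formula states that
$$\mathbb E F(\sigma)=F(0)+\mathbb E\int_0^\sigma\mathcal LF\,dt .$$
We use it only for bounded stopping times $\sigma$ before which all states, rates and jumps are bounded. Paths are right-continuous, and a bar denotes the average over $[0,T]$.

**Lemma 4.** Suppose a process carries vectors $\theta(t),q(t)\in\mathbb R^n$ and a potential $\Phi(t)\ge0$. Put $x=e^\theta$, $s=e^{-\theta}$ and $N=120nT$. Let $\sigma$ be the minimum of $T$ and the first time at which $\Phi\ge N$. Assume that $\Phi(0)\le nT/2$ and that, before time $\sigma$,
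$$\mathcal L\Phi\le(x-v)^\top(s-v)-\tfrac12\|q\|^2+\tfrac n2. \tag{2}$$
Then $\mathbb E\int_0^\sigma\|q\|^2dt\le204nT$. Moreover, with probability at least $1/11$,
$$\Phi<N\text{ throughout }[0,T]\quad\text{and}\quad v^\top(\bar x+\bar s-\bar q)-\|v\|^2\le63n. \tag{3}$$

*Proof.* Let $Z=v^\top(x+s)+\frac12\|q\|^2\ge0$. Since $x^\top s=n$, inequality (2) reads $\mathcal L\Phi\le\|v\|^2+\frac32n-Z$. Hence
$$\mathbb E\Big[\Phi(\sigma)+\int_0^\sigma Z\,dt\Big]\le T(\|v\|^2+2n)\le102nT .$$
This gives the first claim.

By Markov's inequality, with probability at least $1/11$ the bracket is at most $1.1\,T(\|v\|^2+2n)<N$. In that case $\Phi(\sigma)<N$, so $\Phi$ never reaches $N$ and $\sigma=T$. Also $-v^\top q\le\frac12\|q\|^2+\frac12\|v\|^2$ at all times. Averaging gives
$$v^\top(\bar x+\bar s-\bar q)-\|v\|^2\le\bar Z-\tfrac12\|v\|^2\le0.6\|v\|^2+2.2n\le63n. \qquad∎$$

Cauchy–Schwarz gives $\bar x_i\bar s_i\ge1$. Thus, when (3) holds, the first and last conditions in (1) hold with $\hat s=\bar s-\bar q$.

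We write $\psi(t)=e^t+e^{-t}$. For $|\delta|\le1$ we have $e^\delta\le1+\delta+\delta^2$, and therefore
$$\psi(t+\delta)\le\psi(t)+\psi'(t)\delta+\psi(t)\delta^2. \tag{4}$$

## 3. A phase from a sparse preconditioner

Let $\alpha,\kappa\ge1$. An **$(\alpha,\kappa)$-preconditioner** for $V$ is a matrix $K\in\mathbb R^{J\times n}$ without zero rows such that:

- **(K1)** every row lies in $V^\perp$ and has $\ell_1$ norm at most $1$;
- **(K2)** every column has at most $\kappa$ nonzero entries;
- **(K3)** for every $z\in\mathbb R^n$ there is $z'\in z+V$ with $\|z'\|_\infty\le\alpha\|Kz\|_\infty$.

In particular, $J\le\kappa n$ and $\ker K=V$.

**Proposition 5.** Given $v$, an $(\alpha,\kappa)$-preconditioner $K$ and an integer $k\ge1$, there is an algorithm that runs in time $n\cdot(\alpha\kappa k\log n)^{O(1)}$ and, with probability at least $1/20$, does the following. It computes, to within $2^{-k}$ in each coordinate, vectors $\hat x$ and $\bar y$ such that $(\hat x,\ v-K^\top\bar y)$ is a step.

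The proof occupies the rest of this section. Choose $T=O((\alpha+\kappa)\log(n\alpha\kappa))$ so that $T\ge8\kappa$ and $T\ge15\alpha\ln N$, where $N=120nT$.

### 3.1 The process

The state is $(\theta,\zeta)\in\mathbb R^n\times\mathbb R^J$, initially zero. Define
$$x=e^\theta,\qquad s=e^{-\theta},\qquad y=\psi'(\zeta),\qquad q=s+K^\top y-v,$$
$$w_i=x_i+s_i+v_i+\sum_j|K_{ji}|\,\psi(\zeta_j),\qquad \Phi=\sum_i\psi(\theta_i)+\sum_j\psi(\zeta_j).$$

The process follows two rules.

> **Between jumps,** $\theta$ is constant and $\dot\zeta=K(v-x)$.
>
> **Coordinate $i$ jumps** at any rate $\lambda_i\in[8w_i,\,80w_i]$. Put $a_i=q_i/\lambda_i$ and take any $\delta_i\in[a_i+a_i^2,\ a_i+a_i^2+\lambda_i^{-2}]$. The jump is
> $$\theta_i\leftarrow\theta_i+\delta_i,\qquad \zeta\leftarrow\zeta-\delta_iKe_i .$$

The freedom in $\lambda_i$ and $\delta_i$ is there for the implementation. Note that $|q_i|\le w_i$ and $w_i\ge2$, so $|a_i|\le1/8$ and $\lambda_i\ge16$.

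### 3.2 The drift inequality

Put
$$g_i=x_i-s_i-(K^\top y)_i=x_i-v_i-q_i,$$
so that $|g_i|\le w_i$. By (4) and $K_{ji}^2\le|K_{ji}|\le1$, a jump of coordinate $i$ increases $\Phi$ by at most $\delta_ig_i+\delta_i^2w_i$.

Write $\delta_i=a_i+\epsilon_i$. Then $0\le\epsilon_i\le(q_i^2+1)/\lambda_i^2\le1/2$, and
$$\delta_i^2\le2a_i^2+2\epsilon_i^2\le3(q_i^2+1)/\lambda_i^2 .$$
Consequently
$$\lambda_i(\delta_ig_i+\delta_i^2w_i)\le q_ig_i+4(q_i^2+1)\frac{w_i}{\lambda_i}\le q_ig_i+\frac{q_i^2+1}{2}.$$
Between jumps, $\dot\Phi=y^\top K(v-x)=(q+v-s)^\top(v-x)$. Adding the two contributions,
$$\begin{aligned}
\mathcal L\Phi&\le(q+v-s)^\top(v-x)+q^\top(x-v-q)+\tfrac12\|q\|^2+\tfrac n2\\
&=(x-v)^\top(s-v)-\tfrac12\|q\|^2+\tfrac n2 .
\end{aligned}$$
This is (2). Also $\Phi(0)=2n+2J\le4\kappa n\le nT/2$, so Lemma 4 applies. When (3) holds,
$$\|\theta(T)\|_\infty\le\ln N,\qquad\|\zeta(T)\|_\infty\le\ln N. \tag{5}$$

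### 3.3 The dual vector

Set $\hat s=v-K^\top\bar y=\bar s-\bar q$. By (K1) it lies in $v+V^\perp$. To bound $\bar q$ from above, consider
$$E_i(t)=\exp\Big(\int_0^tq_i\,dt'-\theta_i(t)\Big).$$
Since $e^{-a-a^2}\le1-a$ for $|a|\le1/2$,
$$\mathcal LE_i=E_i\big(q_i+\lambda_i(e^{-\delta_i}-1)\big)\le E_i(q_i-\lambda_ia_i)=0 .$$
Thus $\mathbb EE_i(\sigma)\le1$. With probability at least $0.99$, we have $E_i(\sigma)\le100n\le N$ for every $i$. If (3) holds as well, then (5) gives $\bar q_i\le2\ln N/T\le1/5$. Hence $\hat s\ge\bar s-1/5$.

### 3.4 The primal vector

We need a constructive form of (K3). It is a standard multiplicative-weights argument; compare [11].

**Lemma 6.** Suppose $\|Kz\|_\infty\le\gamma/\alpha$ with $\gamma>0$. There is $z'\in z+V$ with $\|z'\|_\infty\le2\gamma$ that can be computed to within $2^{-k}\gamma$ using $O(k\alpha^2\log 2J)$ multiplications by $K$ and $K^\top$.

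*Proof.* Put $\eta=1/(20\alpha)$ and $\xi_0=0$, and iterate
$$f_t=\gamma\,\operatorname{sign}(K^\top\psi'(\xi_t)),\qquad \xi_{t+1}=\xi_t+\eta K(z-f_t)/\gamma .$$
By (K3), $Kz=Kz^*$ for some $z^*$ with $\|z^*\|_\infty\le\gamma$. Hence $\psi'(\xi_t)^\top K(z-f_t)\le0$, and each entry of $\xi$ moves by at most $2\eta$ per iteration. By (4), $\sum_j\psi(\xi_{t,j})\le2Je^{4\eta^2t}$.

Let $z^1$ be the average of the first $t=\lceil100\alpha^2\ln2J\rceil$ vectors $f_0,\dots,f_{t-1}$. Then $\|z^1\|_\infty\le\gamma$ and
$$\|K(z-z^1)\|_\infty=\frac{\gamma\|\xi_t\|_\infty}{\eta t}\le\gamma\Big(\frac{\ln2J}{\eta t}+4\eta\Big)\le\frac{2\gamma}{5\alpha}<\frac{\gamma}{2\alpha}.$$
Repeat with $z-z^1$ and $\gamma/2$, and so on. The sum $z'=z^1+z^2+\cdots$ has $\|z'\|_\infty\le2\gamma$ and $K(z-z')=0$. Its first $k+1$ terms give the required approximation. ∎

The rules of the process give the exact identity
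$$\zeta(T)=T\,K(v-\bar x)-K\theta(T).$$
So, by (5), the vector $z=v-\bar x-\theta(T)/T$ satisfies $\|Kz\|_\infty\le\ln N/T$. Apply Lemma 6 with $\gamma=\alpha\ln N/T$ and put
$$\hat x=\bar x+\theta(T)/T+z'=v-(z-z')\in v+V .$$
Then $\|\hat x-\bar x\|_\infty\le(1+2\alpha)\ln N/T\le1/5$. Hence $(\hat x,\hat s)$ is a step with probability at least $1/11-1/100$.

### 3.5 Implementation

Before time $\sigma$, property (K1) gives
$$\sum_i\lambda_i\le80(\Phi+\|v\|_1)\le160N=:M .$$
Run a Poisson clock of rate $M$. At each tick, select coordinate $i$ with probability $\lambda_i/M$, and do nothing with the remaining probability. With probability at least $0.99$ there are at most $2MT$ ticks in $[0,T]$.

**Maintaining $\zeta$.** Store $p=K(v-x)$. A jump changes at most $\kappa$ entries of $p$ and of $\zeta$. Between jumps that touch row $j$, the entry $\zeta_j$ is a linear function of time with slope $p_j$, so it can be evaluated on demand.

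To *refresh* row $j$, record the current time, the value $\zeta_j$, and $\tilde\psi_j=3\psi(\zeta_j)$. Also add to a running total the integral of $y_j$ since the last refresh, which has a closed form. Row $j$ is refreshed:

- at times $0$ and $T$;
- whenever a jump touches it;
- whenever time $1/|p_j|$ has passed since its last refresh.

Refreshes of the last kind are scheduled in a priority queue. Between refreshes $\zeta_j$ moves by at most $1$, so
$$(3/e)\,\psi(\zeta_j)\le\tilde\psi_j\le3e\,\psi(\zeta_j).$$
The number of scheduled refreshes before time $\sigma$ is at most
$$\int_0^\sigma\|p\|_1\,dt\le\kappa\int_0^\sigma(\|x\|_1+\|v\|_1)\,dt\le2\kappa NT .$$

**Sampling.** Use the rates
$$\lambda_i=16(x_i+s_i+v_i)+8\sum_j|K_{ji}|\tilde\psi_j .$$
They lie in $[8w_i,80w_i]$ with constant relative slack. Keep a binary tree of partial sums with one item of weight $16(x_i+s_i+v_i)$ for each column $i$ and one item of weight $8\tilde\psi_j\sum_i|K_{ji}|$ for each row $j$.

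At a tick, draw each item with probability equal to its weight divided by $M$. If a column is drawn, select it. If row $j$ is drawn, select $i$ with probability proportional to $|K_{ji}|$, using a static table. This selects $i$ with probability $\lambda_i/M$.

Computing $q_i$ and $\lambda_i$ and performing the jump involve at most $\kappa$ rows. The integral of $x_i$ is updated when $i$ jumps. The total cost is $O(\kappa NT\log N)=O(\kappa nT^2\log N)$ operations.

We abandon the attempt if it exceeds its time bound or if the total weight exceeds $M$. The success probability is at least $1/11-2/100>1/20$.

**Precision.** It suffices to use $O(k+\log N)$ bits. Regard $v$, $K$ and the tick times as exact reals whose leading bits the algorithm reads. The leading bits of the exponential waiting times can be sampled with negligible failure probability.

Define $\lambda_i$ to be the rate that the finite-precision sampler actually realizes. It is admissible because of the slack above. The permitted interval for $\delta_i$ has length at least $M^{-2}$, so the algorithm can choose a dyadic $\delta_i$ inside it and store $\theta$ exactly. The analysis of Sections 3.2–3.4 therefore applies exactly to the rates and jumps that the algorithm chooses.

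Given those jumps, each of $p$, $\zeta$, $\bar x$ and $\bar y$ is a sum of $N^{O(1)}$ explicit terms. Before time $\sigma$, these terms and their derivatives in the data are bounded by $N^{O(1)}$. Rounding errors are thus magnified by at most $N^{O(1)}$.

Lemma 6 is also stable. Its potential stays $J^{O(1)}$, a sign can be wrong only on an entry of negligible size, and the gap between $2/5$ and $1/2$ absorbs the resulting error. This proves Proposition 5. ∎

## 4. Minimum-cost flow

Consider an undirected graph with edge capacities $h$. Let $\operatorname{cap}(S)$ be the total capacity of the edges leaving a vertex set $S$. The *congestion* of a flow $f$ is $\|f/h\|_\infty$.

**Fact 7** (Räcke–Shah–Täubig [12] with Peng [13]; Li–Rao–Wang [14]). Given a connected undirected graph with $n$ edges and integer capacities in $[1,W]$, a randomized algorithm computes in time $n\log^{O(1)}(nW)$ a family $\mathcal C$ of nonempty proper vertex subsets. With high probability:

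1. each vertex lies in at most $\log^{O(1)}(nW)$ sets of $\mathcal C$;
2. every demand vector $d$ with sum zero can be routed with congestion at most
$$\log^{O(1)}(nW)\cdot\max_{S\in\mathcal C}\frac{|d(S)|}{\operatorname{cap}(S)} .$$

Parallel edges can be merged. Real capacities can be scaled and rounded to integers at the loss of a factor $2$.

### Proof of Theorem 1

**Standard form.** Demands are net inflows. We may assume that they sum to zero and that all capacities $u_e$ are positive. Put $Q=4mU^2$.

Replace each arc $e=(a,a')$ by a new vertex $t_e$ of demand $u_e$ and two uncapacitated arcs: $a\to t_e$ of cost $c_e$, and $a'\to t_e$ of cost $0$. Decrease the demand of $a'$ by $u_e$. A flow $f_e\in[0,u_e]$ corresponds to flows $f_e$ and $u_e-f_e$ on the two new arcs. Then add a root of demand $0$, joined to every original vertex by an uncapacitated arc of cost $Q$ in each direction.

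The result is a standard-form program whose matrix $A$ is the incidence matrix of a connected graph with $n\le6m$ arcs. The non-root arcs contribute at most $mU^2$ to the cost in absolute value, and $Q>2mU^2$. So an integral optimum uses a root arc exactly when the original instance is infeasible.

**Starting point.** Send $u_e/2$ along both arcs into $t_e$. The remaining imbalance at each original vertex is at most $2mU\le Q$. Correct it by giving the two root arcs at that vertex half-integral flows in $[Q,2Q]$.

Give $t_e$ the potential $-\lceil2Q^2/u_e\rceil$ and every other vertex the potential $0$. Every product $x_is_i$ then lies in $[Q^2/2,\,2Q^2]$. This pair $(x^{\rm init},s^{\rm init})$ is $Q^2$-centred. We run $O(\log(mU))$ phases, until $100n\mu<1$.

**Size of the numbers.** Orthogonality shows that every centred pair $(x,s)$ in the run satisfies
$$(s^{\rm init})^\top x+(x^{\rm init})^\top s=x^\top s+(x^{\rm init})^\top s^{\rm init}\le102nQ^2 .$$
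All initial entries are at least $1/2$, and $x_is_i\ge\mu/2$. Hence every $x_i$, $s_i$ and $h_i$ lies between $(mU)^{-O(1)}$ and $(mU)^{O(1)}$.

**The preconditioner.** In each phase, forget the arc directions, give arc $i$ capacity $h_i$, and apply Fact 7. For each $S\in\mathcal C$, let $K$ have the row
$$\mathbf 1_S^\top AH/\operatorname{cap}(S).$$
This row lies in $V^\perp$. Its nonzero entries are $\pm h_i/\operatorname{cap}(S)$ on the arcs crossing $S$, so its $\ell_1$ norm is $1$. This is (K1).

An arc crosses $S$ only if $S$ contains one of its endpoints. So (K2) holds with $\kappa=\log^{O(1)}(mU)$.

For any $z$, the flow $Hz$ meets the demand $d=AHz$, and $(Kz)_S=d(S)/\operatorname{cap}(S)$. Fact 7 provides a flow $Hz'$ with the same demand and $\|z'\|_\infty\le\alpha\|Kz\|_\infty$, where $\alpha=\log^{O(1)}(mU)$. This is (K3).

**Completing a phase.** Apply Proposition 5 with $k=C\lceil\log(mU)\rceil$ for a sufficiently large constant $C$, and then apply Lemma 3. The new flow is $\frac34H\hat x+\frac14x^0$. The potentials increase by
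$$\tfrac34\,\mu\sum_{S\in\mathcal C}\bar y_S\mathbf 1_S/\operatorname{cap}(S).$$

Round the computed flows and potentials to multiples of $2^{-k}$. Route the remaining conservation errors, which are also multiples of $2^{-k}$, along a spanning tree. All linear constraints now hold exactly. On a successful attempt, each $x_i$ and $s_i$ is within $(mU)^{O(1)}2^{-k}$ of its value in Lemma 3, and the slack in that lemma absorbs this error.

We check exactly that the new pair is positive and $0.9\mu$-centred, and repeat the phase otherwise. Each phase takes expected time $m\log^{O(1)}(mU)$.

**Rounding.** The final flow costs less than $\mathrm{OPT}+1$. We round it bit by bit, as in [18]. For $j=k,\dots,1$, the arcs whose flow is an odd multiple of $2^{-j}$ have even degree at every vertex, because the demands are integers. Decompose these arcs into edge-disjoint undirected cycles. Push $2^{-j}$ around each cycle in a direction of nonpositive cost. The flow stays nonnegative and becomes a multiple of $2^{-j+1}$.

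After $O(kn)$ operations the flow is integral and still costs less than $\mathrm{OPT}+1$. Costs are integers, so it is optimal. ∎

## 5. Linear programs of small treewidth

Here we replace the cut preconditioner by the orthogonal projection $\Pi$ onto $V^\perp$. In Sections 5.1–5.3 the program is in standard form, and $A$ has full row rank and a given tree decomposition of width $O(\tau)$.

### 5.1 The process

The state is $\theta\in\mathbb R^n$, initially zero. Put $x=e^\theta$, $s=e^{-\theta}$, $\Phi=\sum_i\psi(\theta_i)$ and
$$q=(I-\Pi)(s-v)-\Pi(x-v).$$

> **Coordinate $i$ jumps** at rate $\lambda_i=2(x_i+s_i)+10q_i^2$, by $\delta_i=q_i/\lambda_i$. Nothing moves between jumps.

Choose $T=O(\log n)$ with $T\ge20\ln N$, where $N=120nT$. By the definition of $q$,
$$x+q-v=(I-\Pi)(x+s-2v)\in V,\qquad s-q-v=\Pi(x+s-2v)\in V^\perp. \tag{6}$$
These two vectors are orthogonal, which gives
$$q^\top(x-s)=(x-v)^\top(s-v)-\|q\|^2 .$$
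Since $|\delta_i|\le1$, inequality (4) yields
$$\mathcal L\Phi\le q^\top(x-s)+\sum_i\frac{q_i^2(x_i+s_i)}{\lambda_i}\le(x-v)^\top(s-v)-\tfrac12\|q\|^2 .$$
Also $\Phi(0)=2n\le nT/2$, so Lemma 4 applies.

Put $\hat x=\bar x+\bar q$ and $\hat s=\bar s-\bar q$. By (6), they lie in $v+V$ and $v+V^\perp$ respectively. To bound $\bar q$, define
$$E_i^\pm(t)=\exp\Big(\pm\Big(\theta_i(t)-\int_0^tq_i\,dt'\Big)-\frac t{10}\Big).$$
Then
$$\frac{\mathcal LE_i^\pm}{E_i^\pm}=\lambda_i(e^{\pm\delta_i}-1)\mp q_i-\frac1{10}\le\frac{q_i^2}{\lambda_i}-\frac1{10}\le0 .$$
With probability at least $0.99$, all $E_i^\pm(\sigma)$ are at most $200n\le N$. If (3) also holds, then
$$\|\bar q\|_\infty\le\frac1{10}+\frac{2\ln N}T\le\frac15,$$
so $(\hat x,\hat s)$ is a step.

By Lemma 4, the expected number of jumps up to time $\sigma$ is
$$\mathbb E\int_0^\sigma(2\Phi+10\|q\|^2)\,dt\le2NT+2040nT\le3NT .$$
So with probability at least $0.99$ there are at most $300NT=\widetilde O(n)$ jumps. It remains to simulate each jump in $\widetilde O(\tau)$ operations.

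### 5.2 A sparse orthonormal basis

**A tree on the columns.** The support of each column of $A$ is a clique of the dual graph, so it lies in some bag. For each column, attach a copy of such a bag as a marked leaf. Duplicate bags so that the decomposition tree has maximum degree three. Then recursively delete an edge that splits the marked leaves of the current component in ratio at most $2:1$.

In $\widetilde O(n\tau)$ time, this gives a binary tree of depth $D=O(\log n)$ whose leaves are the columns. Let $E_\nu$ be the set of columns below node $\nu$. Let $\partial\nu$ be the set of rows with nonzero entries both inside and outside $E_\nu$. The bags containing such a row form a connected subtree, which must contain one of the at most $D$ deleted edges bordering the component of $\nu$. Hence $|\partial\nu|\le\beta$ for some $\beta=O(\tau\log n)$.

Assign each row to the lowest node $\nu$ such that $E_\nu$ contains its support. Let $F_\nu$ be the set of rows assigned to $\nu$. The rows are independent, so $|F_\nu|\le|E_\nu|$. If $\nu$ has children $a$ and $b$, then $F_\nu\cup\partial\nu=\partial a\cup\partial b$. In particular $|F_\nu|=O(\beta)$.

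**Lemma 8.** In $\widetilde O(n\tau^{\omega-1})$ operations one can compute a matrix $W$ with orthonormal rows such that $\Pi=W^\top W$. It consists of one block $W_\nu$ per node, and $W_\nu$ has $|F_\nu|$ rows supported on $E_\nu$. Thus every column of $W$ has $\widetilde O(\tau)$ nonzero entries.

*Proof.* Let $U_\nu$ be the span of the rows of $AH$ assigned to the subtree of $\nu$. Working upward, we compute $W_\nu$ and a matrix $C_\nu$. The matrix $C_\nu$ consists of the rows $\partial\nu$ of $AH$, restricted to $E_\nu$ and projected onto the orthogonal complement of $U_\nu$.

At a leaf, let $C$ be the nonzero part of its column. At a node with children $a$ and $b$, let $C=[\,C_a\ \ C_b\,]$, with rows indexed by $\partial a\cup\partial b$ and missing rows filled by zeros. The spaces $U_a$ and $U_b$ have disjoint supports. So $C$ consists of the rows $F_\nu\cup\partial\nu$ of $AH$, restricted to $E_\nu$ and projected off $U_a\oplus U_b$.

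The rows $F_\nu$ of $C$ are independent. Orthonormalize them by a Cholesky factorization of their Gram matrix, and call the result $W_\nu$. Set
$$C_\nu=C_{\partial\nu}-(C_{\partial\nu}W_\nu^\top)W_\nu ,$$
where $C_{\partial\nu}$ denotes the rows $\partial\nu$ of $C$. By induction, the blocks in the subtree of $\nu$ form an orthonormal basis of $U_\nu$. At the root this space is $V^\perp$.

Using square block multiplication, a node costs $\widetilde O(|E_\nu|\beta^{\omega-1})$ if $|E_\nu|\ge\beta$. Otherwise it costs $\widetilde O(\beta|E_\nu|^{\omega-1})$, which obeys the same bound because $\omega\ge2$. Finally, $\sum_\nu|E_\nu|=O(n\log n)$. ∎

Applying the same row operations to a right-hand side gives the least-norm solution of a system $A\xi=b'$ within the same time bound.

### 5.3 Simulating a jump

Maintain $z^x=W(x-v)$, $z^s=W(s-v)$ and $z=z^x+z^s$. Then
$$q=s-v-W^\top z,\qquad \|q\|^2=\|s-v\|^2-\|z^s\|^2+\|z^x\|^2 .$$
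A jump of coordinate $i$ changes only the blocks $z_\nu$ on the path from $i$ to the root. So in $\widetilde O(\tau)$ operations we can perform a jump, evaluate any one $q_i$, and maintain the exact total rate $2\Phi+10\|q\|^2$.

The total rate determines the distribution of the waiting time until the next jump. Sampling $i$ proportionally to $x_i+s_i$ is done with partial sums. It remains to sample $i$ proportionally to $q_i^2$.

**Sketches.** Draw a Gaussian Johnson–Lindenstrauss matrix $G$ with $O(D^2\log n)$ rows and $n$ columns. Let $G_\nu$ be $G$ with the columns outside $E_\nu$ set to zero. For each node $\nu$ and each $\rho$ equal to or above $\nu$, precompute
$$\Gamma_{\nu\rho}=G_\nu W_\rho^\top .$$
Summing upward over children, this takes $\widetilde O(n\tau)$ operations in total. Maintain
$$g_\nu=G_\nu(s-v)-\sum_{\rho\text{ in the subtree of }\nu}\Gamma_{\rho\rho}z_\rho .$$
A jump changes $g_\nu$ only along one path to the root. There it can be recomputed from $g_\nu=g_a+g_b-\Gamma_{\nu\nu}z_\nu$. The support property of $W$ gives
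$$G_\nu q=g_\nu-\sum_{\rho\text{ strictly above }\nu}\Gamma_{\nu\rho}z_\rho .$$
So each update and each evaluation of $G_\nu q$ costs $\widetilde O(\tau)$.

**Exact sampling.** Call a state *good* if, for every node $\nu$,
$$\|G_\nu q\|^2\in\Big(1\pm\frac1{4D}\Big)\|q_{E_\nu}\|^2 .$$
Descend from the root, choosing each child $a$ with probability proportional to $\|G_aq\|^2$. In a good state with $q\ne0$, this reaches leaf $i$ with probability
$$\varpi_i\ge\Big(1-\frac1{2D}\Big)^D\frac{q_i^2}{\|q\|^2}\ge\frac{q_i^2}{2\|q\|^2},$$
and the descent computes $\varpi_i$. Accept $i$ with probability $q_i^2/(2\varpi_i\|q\|^2)$, and otherwise try again. Each trial succeeds with probability $1/2$, and the accepted index has exactly the desired distribution.

For every fixed $G$, the simulation and the ideal process therefore have the same transition law at good states. Couple them until the first state that is not good. The ideal process is independent of $G$. By the Johnson–Lindenstrauss lemma and a union bound, its first $300NT+1$ states are all good with probability at least $0.99$.

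Stop the attempt after a sufficiently large $O(NT)$ number of sampling trials, which loses at most another $0.01$ in probability. The attempt produces a step with probability at least $1/11-4/100>1/20$.

The averages $\bar x$ and $\bar s$ are accumulated at jumps. The vector $\bar q$ is an affine function of them and is computed using $W$. By Lemma 3, a phase takes an expected $\widetilde O(n\tau^{\omega-1})$ operations.

### 5.4 Proof of Theorem 2

If $c=0$, replace it by any nonzero vector. Scale so that $L=R=1$; then $r\le1/2$.

Shrink the box by $\Delta=\varepsilon r/2$ on every side, and translate the shrunken box to $[0,u']$. Mix an optimal solution with weight $1-\varepsilon/2$ and the promised interior point with weight $\varepsilon/2$. This shows that some $x^\dagger\in[0,u']$ satisfies $Ax^\dagger=b$ and $c^\top x^\dagger\le\mathrm{OPT}+\varepsilon/2$.

With $Q=2/\Delta$, consider the program
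$$\begin{aligned}
\min\quad&c^\top x+Q\,\mathbf 1^\top(z^++z^-)\\
\text{subject to}\quad&A(x+z^+-z^-)=b,\qquad x+x'=u',\qquad x,x',z^+,z^-\ge0 .
\end{aligned}$$
It has $4n$ variables and full row rank. Each new row is adjacent only to the support of one column of $A$. Attaching one new bag per such row gives a tree decomposition of width at most $\tau+1$.

**Starting point.** Let $\xi$ be the least-norm solution of $A\xi=b-Au'/2$. Then $\|\xi\|\le\|x^\dagger-u'/2\|\le1$. Start from
$$x=x'=u'/2,\qquad z^+=2+\xi,\qquad z^-=2 .$$
Use dual multiplier $0$ on the old rows and $-2Q/u_i'$ on the $i$-th new row. Every product of a variable with its dual slack then lies in $[Q/2,3Q]$, so the pair is $Q$-centred. After $O(\log(n/(\varepsilon r)))$ phases, the gap is at most $\varepsilon/2$.

**Output.** At that point
$$c^\top x+Q\,\mathbf 1^\top(z^++z^-)\le c^\top x^\dagger+\varepsilon/2\le\mathrm{OPT}+\varepsilon .$$
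Since $|c^\top(x-x^\dagger)|\le1$, it follows that $\mathbf 1^\top(z^++z^-)\le2/Q=\Delta$. Hence $\tilde x=x+z^+-z^-$ lies in the original box and satisfies $A\tilde x=b$. Since $\|c\|_\infty\le1\le Q$, its cost is at most the left side of the display, and so at most $\mathrm{OPT}+\varepsilon$. ∎

## 6. What remains open

Both algorithms are randomized and weakly polynomial, and we have not optimized the logarithmic factors. We do not settle the question from [3] of solving every planar linear program in nested-dissection time $n^{\omega/2}$.
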